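\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[Variation of maximal operators and Ricci curvature]{On the variation of the heat flow and Poisson maximal operators under a Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the heat flow and Poisson maximal operators satisfy the endpoint inequality $\|\nabla u^*\|_1\le C\|\nabla u_0\|_1$, and its analogue for functions of bounded variation, on every complete Riemannian manifold of nonnegative Ricci curvature. The constant depends only on the dimension. For the heat flow on a bounded time interval any lower bound on the Ricci curvature suffices. As a consequence, the full heat flow maximal operator satisfies the inequality on every closed manifold.
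\end{abstract}

\section{Introduction}
\subsection{Background}
Kinnunen \cite{Ki} proved that the Hardy--Littlewood maximal operator $M$ is bounded on $W^{1,p}(\R^d)$ for $p>1$. Haj\l asz and Onninen \cite{HO} asked whether
\begin{equation}\label{HO}
\|\nabla Mf\|_1\le C\,\|\nabla f\|_1,
\end{equation}
although $M$ is unbounded on $L^1$. On the line this was shown in \cite{Ta,AP} for the non-centered operator and by Kurka \cite{Ku} for the centered one. Weigt \cite{We} treated non-centered cubes in all dimensions. Very recently \eqref{HO} was obtained for centered disks in a preprint of OpenAI \cite{OA}, and Long \cite{Lo} extended that proof to convex bodies of class $C^{1,\theta}$ in $\R^d$.

\medskip

Carneiro and Svaiter \cite{CS} studied the same question for the maximal operators of the heat flow and of the harmonic extension. They showed that these do not increase $\|\nabla f\|_p$ when $d=1$ and $p\ge1$, or when $d>1$ and $p\in\{2,\infty\}$, and left open the case $p=1$, $d>1$. Their method was carried to the torus and the sphere in \cite{CFS} and to gradient flows in \cite{BES}. At the endpoint there are results for radial functions on $\R^d$ and polar functions on the sphere \cite{CGR}, for gradients in the Hardy space $H^1$ \cite{PPSS}, and for radial characteristic functions \cite{CW}. The endpoint theorem of \cite{Lo} concerns compactly supported kernels on $\R^d$.

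\medskip

The two operators of \cite{CS} are defined by differential equations, so they make sense on any Riemannian manifold. If $\Ric\ge0$, Kinnunen's argument survives for $p>1$: one combines the inequality $|\nabla e^{t\Delta}f|\le e^{t\Delta}|\nabla f|$ with Stein's maximal theorem \cite{St}. At $p=1$ there is no such theorem, and one has to find a cancellation. In $\R^d$ it comes from constant directions: averaging preserves monotonicity in a fixed direction, and so does taking a supremum. A curved manifold has in general no parallel vector fields, and a Ricci bound controls neither the injectivity radius nor the sectional curvature.

\medskip

We show that the Ricci bound alone is nevertheless enough. Our theorems contain the case left open in \cite{CS} and remove the symmetry assumption from the heat flow and Poisson results of \cite{CGR}. We know of no earlier endpoint bound for a centered maximal operator on a general class of curved spaces. We do not obtain sharp constants. We also prove nothing about the centered Hardy--Littlewood operator, either on manifolds or in connection with the conjecture that $C=1$ on the line.

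\section{Main results}

\subsection{The setting}
Let $\M$ be a complete connected Riemannian manifold of dimension $d$, without boundary. We write $\rho$ for the distance, $B_r(x)$ for balls and $\Delta\le0$ for the Laplace--Beltrami operator. Integrals without a domain are over $\M$ with respect to volume. The variation of $g\in L^1_{\rm loc}(\M)$ is
$$V(g)=\sup\Big\{\int g\,\Div X;\ X \text{ a $C^\infty_c$ vector field},\ |X|\le1\Big\},$$
and $BV(\M)=\{g\in L^1(\M);\ V(g)<\infty\}$.

\subsubsection{Heat flow maximal operator}
Let $H_t=e^{t\Delta}$. For $0<T\le\infty$ put
$$u^*(x)=\sup_{0<t<T}H_t|u_0|(x).$$

\begin{theorem}\label{thm_heat}
Suppose that $\Ric\ge-K$ with $K\ge0$, and that $T<\infty$ if $K>0$. There is a constant $C$, depending only on $d$ and $KT$ (only on $d$ if $K=0$), with the following properties.
\begin{itemize}
\item[(i)] If $u_0\in BV(\M)$, then $u^*\in L^1_{\rm loc}(\M)$ and $V(u^*)\le C\,V(u_0)$.
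\item[(ii)] If $u_0\in W^{1,1}(\M)$, then $u^*\in W^{1,1}_{\rm loc}(\M)$ and $\|\nabla u^*\|_1\le C\,\|\nabla u_0\|_1$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
If $\M$ is compact, of any curvature, then {\rm(i)} and {\rm(ii)} hold for $T=\infty$, with a constant depending on $\M$.
\end{corollary}

\subsubsection{Poisson maximal operator}
Let $P_y=e^{-y\sqrt{-\Delta}}$, so that $P_yu_0$ is harmonic on $\M\times(0,\infty)$, and put
$$u^\star(x)=\sup_{y>0}P_y|u_0|(x).$$

\begin{theorem}\label{thm_Poisson}
Suppose that $\Ric\ge0$. There is a constant $C$, depending only on $d$, with the following properties.
\begin{itemize}
\item[(i)] If $u_0\in BV(\M)$, then $u^\star\in L^1_{\rm loc}(\M)$ and $V(u^\star)\le C\,V(u_0)$.
\item[(ii)] If $u_0\in W^{1,1}(\M)$, then $u^\star\in W^{1,1}_{\rm loc}(\M)$ and $\|\nabla u^\star\|_1\le C\,\|\nabla u_0\|_1$.
\end{itemize}
\end{theorem}

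The proofs replace constant directions by vector fields $Y_k$, one for each scale, which are nearly parallel to the gradient of the flow. We build them from large scales to small ones by running the flow on vector fields and correcting it wherever it has gone off course. Each correction increases a pairing with the initial gradient, and this pairing never exceeds $\|\nabla u_0\|_1$. Hence the total cost of the corrections is bounded. A random splitting of the scales then reduces the theorems to an integration by parts in which only $\Div Y_k$ appears. This matters because the divergence, unlike the full covariant derivative, is controlled pointwise by a Ricci bound.

\medskip

The idea of carrying a direction across scales and paying for its changes appears in the ``direction history'' of \cite{OA,Lo}. It is also close in spirit to the $\ep$-approximation of bounded harmonic functions by Varopoulos and Garnett \cite[Chapter VIII]{Ga}. The counting of corrections resembles the classical mistake bound for the perceptron. In Section \ref{sec_limit} we remove the singular part of the derivative by a contact set argument of the kind used in \cite{LW,Lo}.

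\section{A calibration for both flows}

Constants $C,c>0$ depend only on $d$ and $KT$. From Lemma \ref{lem_cal} on they may also depend on parameters $q,\gamma,\lambda_0$, which will be fixed in terms of $d$ and $KT$. We set $\ep=1/100$. The functions $\zeta_R\in C_c^\infty(\M)$ are cutoffs with $0\le\zeta_R\le 1$, $\zeta_R\to1$ and $\|\nabla\zeta_R\|_\infty\to0$ as $R\to\infty$.

\subsection{Preliminaries}
We use the following standard facts for $0<t\le16T$. The heat kernel $h_t$ is symmetric, has integral one, and satisfies \cite{LY,JLZ}
\begin{equation}\label{gauss}
h_t(x,z)\ge\frac{c\,e^{-\rho(x,z)^2/3t}}{|B_{\sqrt t}(x)|},\qquad
h_t(x,z)+\sqrt t\,|\nabla_xh_t(x,z)|\le\frac{C\,e^{-\rho(x,z)^2/5t}}{|B_{\sqrt t}(x)|}.
\end{equation}
With the Bishop--Gromov inequality this gives $|\nabla_xh_t|\le Ct^{-1/2}h_{2t}$ for $t\le 8T$. A positive solution $w=H_tg$ obeys the Li--Yau inequality \cite{LY}
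\begin{equation}\label{LY}
\frac{|\nabla w|^2}{w}\le2\Delta w+\frac{C_0}{t}\,w,\qquad\text{so that $t^{C_0}H_tg$ is nondecreasing in $t$.}
\end{equation}
For bounded $g$ one has the reverse Poincar\'e inequality \cite[Section 4.7]{BGL}
\begin{equation}\label{revP}
|\nabla H_tg|^2\le Ct^{-1}H_t(g^2).
\end{equation}
Let $\vec H_t$ be the symmetric semigroup on vector fields generated by $-(\nabla^*\nabla+\Ric+K)$. For bounded or integrable $X$ and for $f\in C_c^\infty(\M)$ we have \cite{Ba}
\begin{equation}\label{dom}
|\vec H_tX|\le H_t|X|,\qquad \vec H_t\nabla f=e^{-Kt}\nabla H_tf.
\end{equation}
By duality, $\Div\vec H_tX(x)=-e^{-Kt}\int\nabla_zh_t(x,z)\cdot X(z)\dd z$, and therefore
\begin{equation}\label{divH}
|\Div\vec H_tX|\le Ct^{-1/2}H_{2t}|X|\qquad(t\le 8T).
\end{equation}

Now let $K=0$. We have $P_y=\frac{y}{2\sqrt\pi}\int_0^\infty t^{-3/2}e^{-y^2/4t}H_t\dd t$, and we define $\vec P_y$ from $\vec H_t$ by the same formula. Then \eqref{dom} holds for $\vec P_y$ and $P_y$. By \eqref{gauss} and volume doubling, the kernel $p_y(x,z)$ is comparable to
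\begin{equation}\label{pois}
\frac{y}{(y+\rho(x,z))\,|B_{y+\rho(x,z)}(z)|}.
\end{equation}
In particular $p_y\le Cp_{y'}$ when $\frac18\le y/y'\le8$, and for $R\ge1$
\begin{equation}\label{pois2}
p_y(x,z)\le C\Big(1+\frac{\rho(x,x')}{y}\Big)^{d+1}p_y(x',z),\qquad\int_{\rho(x,z)>Ry}p_y(x,z)\dd z\le\frac CR.
\end{equation}
Differentiating under the subordination integral, we also obtain
\begin{equation}\label{pois3}
|\nabla P_yg|+|\partial_yP_yg|\le\frac Cy\,P_y|g|,\qquad|\Div\vec P_yX|+|\partial_y\vec P_yX|\le\frac Cy\,P_y|X|.
\end{equation}

In the rest of this section $(S_t,\vec S_t,r(t))$ stands for either $(H_t,\vec H_t,\sqrt t)$ or $(P_t,\vec P_t,t)$. In the second case $K=0$ and $T=\infty$.

\begin{lemma}\label{lem_common}
Let $|g|\le1$, $|X|\le1$ and $0\le s\le t\le2T$, $t>0$. Then
\begin{gather}
|\nabla S_tg|+|\Div\vec S_tX|\le C/r(t),\label{S2}\\
|S_tg-S_sg|+|\vec S_tX-\vec S_sX|\le C_*\big((t-s)/t\big)^{1/2},\label{S3}
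\end{gather}
with a constant $C_*\ge1$.
\end{lemma}

\begin{proof}
Only \eqref{S3} for the heat flow is not immediate. We may assume that $0<\sigma:=(t-s)/t\le\frac12$. The kernel of $\vec H_t-\vec H_s$ at $x$ is $(\vec H_{3t/4}-\vec H_{s-t/4})\vec h_{t/4}(x,\cdot)$. By the spectral theorem, \eqref{dom} and \eqref{gauss}, its $L^2$-norm is at most $C\sigma|B_{\sqrt t}(x)|^{-1/2}$. Use Cauchy--Schwarz on $B_{R\sqrt t}(x)$ and the Gaussian bound outside. For $R\ge1$ this bounds the $L^1$-norm by $C\sigma e^{C'R}+Ce^{-cR^2}$. Take $R=1+(2C')^{-1}\log(1/\sigma)$. The scalar case is identical.
\end{proof}

Both theorems will follow from an estimate that is uniform in the number of scales.

\begin{proposition}\label{prop}
There is $q\in(1,\frac65]$ with the following property. Let $f\in C_c^\infty(\M)$ be real-valued, let $t_k=t_0q^k$ with $t_0>0$, and let $N\ge 2$ satisfy $t_{N+1}\le T$. Then $m=\max_{t_0\le t\le t_{N+1}}S_tf$ satisfies $\|\nabla m\|_1\le C\,\|\nabla f\|_1$.
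\end{proposition}

We fix the notation for its proof. Put $\mu=\|\nabla f\|_1$, $u(t)=S_tf$ and $I_k=[t_k,t_{k+1}]$. The functions
$$v_k=\max_{t\in I_k}u(t)\qquad(0\le k\le N)$$
are integrable and locally Lipschitz, and $m=\max_kv_k$. At a point of differentiability, $\nabla v_k=\nabla u(t)$ for every maximizing $t\in I_k$. Write
$$\alpha(t)=\vec S_t\nabla f=e^{-Kt}\nabla u(t),\qquad a(t)=|\alpha(t)|,\qquad A(t)=\int a(t),$$
and choose measurable unit fields $\theta(t)$ with $\alpha=a\theta$. A subscript $k$ on $\alpha,a,A,\theta,r$ means evaluation at $t_k$. For $s\le t$ we have $S_{t-s}a(s)\ge a(t)$. Hence $A$ is nonincreasing, $A\le\mu$, and
\begin{equation}\label{defect}
\int\phi\,S_{t-s}a(s)\le\int\phi\,a(t)+A(s)-A(t)\qquad(0\le\phi\le1).
\end{equation}

\subsection{The gradient of a maximum}

\begin{lemma}\label{lem_env}
Let $Y_0,\dots,Y_N$ be locally Lipschitz vector fields with $|Y_k|\le2$. Let $\pi_0,\dots,\pi_{N-1}:\M\to[0,1]$ be locally Lipschitz, with $|Y_k-Y_{k+1}|\le\pi_k/8$. Put $\pi_{-1}=\pi_N=1$, $E_0=E_N=\emptyset$ and
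$$E_k=\big\{v_k\ge\max(v_{k-1},v_{k+1}),\ \ \nabla v_k\cdot Y_k<\tfrac14|\nabla v_k|\big\}\qquad(0<k<N).$$
Then
\begin{align*}
\|\nabla m\|_1\le{}&34\sum_{k=0}^N\int(\one_{E_k}+\pi_{k-1}+\pi_k)|\nabla v_k|\\
&+32\sum_{k=0}^{N-1}\int|v_k-v_{k+1}|\Big(|\Div Y_k|+\sum_{i=k}^{N-1}|\nabla\pi_i|\Big).
\end{align*}
\end{lemma}

\begin{proof}
Let $U_{k,j}=\max_{k\le i\le j}v_i$. For $k<j$ let $\delta_{k,j}=U_{k,j}-U_{k+1,j}$, so that $0\le\delta_{k,j}\le|v_k-v_{k+1}|$. Fix a point $x$ at which all these functions are differentiable.

Cut $\{0,\dots,N\}$ between $k$ and $k+1$ with probability $\pi_k(x)$, independently for each $k$, and call the resulting intervals \emph{runs}. The run containing $k$ ends at $j$ with probability
$$\nu_{k,j}=\pi_j\prod_{k\le i<j}(1-\pi_i).$$
The expected value of the sum of $|\nabla U_{k,j}|$ over all runs $[k,j]$ is thus
$$\Sigma=\sum_{k\le j}\pi_{k-1}\nu_{k,j}|\nabla U_{k,j}|.$$
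Some run always contains an index at which $m(x)$ is attained, so $|\nabla m|\le\Sigma$.

Consider a run $[k_0,j]$, and let $\iota$ be an index in it at which $v_\iota(x)$ is largest. Then $\nabla U_{k_0,j}=\nabla U_{\iota,j}=\nabla v_\iota$ at $x$. For $k_0\le k<\iota$ the nonnegative function $\delta_{k,j}$ vanishes at $x$, and so does its gradient. By telescoping,
$$\nabla v_\iota\cdot Y_\iota=\nabla v_j\cdot Y_j+\sum_{k=k_0}^{j-1}\nabla\delta_{k,j}\cdot Y_k+\sum_{k=\iota}^{j-1}\nabla U_{k+1,j}\cdot(Y_k-Y_{k+1}).$$
The quantity $|\nabla v_\iota|-4\nabla v_\iota\cdot Y_\iota$ is at most $9|\nabla v_\iota|$. It can be positive only if $x\in E_\iota$ or $\iota\in\{k_0,j\}$. Therefore
\begin{align*}
|\nabla U_{k_0,j}|\le{}&9\sum_{k=k_0}^j\one_{E_k}|\nabla v_k|+9|\nabla v_{k_0}|+17|\nabla v_j|\\
&+\sum_{k=k_0}^{j-1}\Big(4\nabla\delta_{k,j}\cdot Y_k+\frac{\pi_k}2|\nabla U_{k+1,j}|\Big).
\end{align*}
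Sum over the runs and take expectations. Since $\nu_{k,j}\le\nu_{k+1,j}$ for $k<j$, the last term contributes at most $\Sigma/2$. We arrive at
$$\tfrac12|\nabla m|\le\tfrac12\Sigma\le17\sum_k(\one_{E_k}+\pi_{k-1}+\pi_k)|\nabla v_k|+4\sum_{k<j}\nu_{k,j}\nabla\delta_{k,j}\cdot Y_k.$$
For fixed $k$, the probability vector $(\nu_{k,j})_j$ is affine in each $\pi_i$. Hence $\sum_j|\nabla\nu_{k,j}|\le2\sum_{i\ge k}|\nabla\pi_i|$. Multiply by $\zeta_R$, integrate the last sum by parts and let $R\to\infty$.
\end{proof}

\subsection{Construction of the vector fields}

\begin{lemma}[Calibration]\label{lem_cal}
Fix $q\in(1,\frac65]$, $\gamma\in(0,\frac12]$ and $\lambda_0\ge2$, and put $\lambda_l=\lambda_0q^{-\gamma l}$. Given measurable sets $G_0,\dots,G_N$, there are measurable sets $W_k\subset G_k$ and locally Lipschitz vector fields $Y_k$ with the following properties.
\begin{itemize}
\item[(i)] The numbers $\beta_k=\int_{W_k}a_k$ satisfy $\sum_k\beta_k\le C\mu$.
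\item[(ii)] $|Y_k|\le2$, $|Y_k-Y_{k+1}|\le\ep$, and $|\theta_k-Y_k|\le2\ep$ on $G_k\setminus W_k$.
\item[(iii)] Put $\phi_j=S_{t_j}\one_{W_j}$ and $\Omega_{j,k}=\{\phi_j>\lambda_{j-k+1}\}$. Then
$$\|\nabla m\|_1\le C\big(\|\nabla v_0\|_1+\|\nabla v_N\|_1+\mathcal I+\mathcal J\big),$$
where, with $E_k$ as in Lemma \ref{lem_env},
$$\mathcal I=\sum_k\int_{E_k}|\nabla v_k|,\qquad\mathcal J=\sum_{0\le k<j\le N}\int_{\Omega_{j,k}}\Big(\lambda_{j-k}|\nabla v_k|+\frac{|v_k-v_{k+1}|}{r_j}\Big).$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $\eta\in(0,1)$ be small. Start from $X_{N+1}=0$ and define, for $k=N,\dots,0$,
\begin{gather*}
X_k'=\vec S_{t_{k+1}-t_k}X_{k+1},\qquad W_k=G_k\cap\{|\theta_k-X_k'|>\ep\},\\
F_k=\eta\,(\theta_k-X_k')\one_{W_k},\qquad X_k=X_k'+F_k.
\end{gather*}
By induction and convexity of the unit ball, $|X_k'|\le1$ and $|X_k|\le1$. On $W_k$ we have $1-\theta_k\cdot X_k'\ge\frac12|\theta_k-X_k'|^2\ge\ep^2/2$. The symmetry of $\vec S_t$ then gives
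$$\int\alpha_k\cdot X_k=\int\alpha_{k+1}\cdot X_{k+1}+\eta\int_{W_k}a_k(1-\theta_k\cdot X_k')\ge\int\alpha_{k+1}\cdot X_{k+1}+\frac{\eta\ep^2}2\beta_k.$$
Since $\int\alpha_0\cdot X_0\le\mu$, we obtain (i) once $\eta$ is fixed.

We have $X_k=\sum_{j\ge k}\vec S_{t_j-t_k}F_j$. We replace each summand by the smooth field $Q_j=\vec S_{t_j}F_j$, which does not depend on $k$, and switch this field on gradually. Note that $|Q_j|\le2\eta\phi_j$ and $0\le\phi_j\le1\le\lambda_1$. Set
\begin{gather*}
Y_k=\sum_{j>k}\frac{(\phi_j-\lambda_{j-k})_+}{\phi_j}\,Q_j,\\
\pi_k=16\eta\sum_{j>k}\big[(\phi_j-\lambda_{j-k})_+-(\phi_j-\lambda_{j-k-1})_+\big]\qquad(0\le k<N),
\end{gather*}
where the quotient is read as zero if $\phi_j=0$. Then $|Y_k-Y_{k+1}|\le\pi_k/8$ and $0\le\pi_k\le16\eta\lambda_0$. By \eqref{S3},
$$|X_k-Y_k|\le2\eta\sum_{l\ge0}\big(C_*q^{-l/2}+\lambda_l\big).$$
Fix $\eta$ so that the last two upper bounds are at most $\ep$. This gives (ii).

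Each of $\pi_0,\dots,\pi_{N-1}$ that has index $k-1$ or $k$ is at most $C\sum_{j>k}\lambda_{j-k}\one_{\Omega_{j,k}}$. In $\nabla\pi_i$, the term of index $j$ equals $16\eta\nabla\phi_j$ on $\{\lambda_{j-i}<\phi_j<\lambda_{j-i-1}\}$ and vanishes almost everywhere else. These sets are disjoint as $i$ varies. Using \eqref{S2} and $|Q_j|\le2\eta\phi_j$, we get
$$|\Div Y_k|+\sum_{i\ge k}|\nabla\pi_i|\le C\sum_{j>k}r_j^{-1}\one_{\Omega_{j,k}}\qquad\text{a.e.}$$
Now (iii) follows from Lemma \ref{lem_env}.
\end{proof}

\section{Proof of Proposition \ref{prop} - Heat kernel}

\subsection{Preliminaries}
Choose $q\in(1,\frac65]$ with $C_*(2(q^2-1))^{1/2}\le\ep$, and let $L$ be the least integer with $q^L\ge3$. We apply Lemma \ref{lem_cal} with
$$G_k=\M,\qquad\gamma=\tfrac12,\qquad\lambda_0=(C_*+1)\,q^{(L+2)/2}.$$
Define
$$b_k=H_{t_{k+L}-t_k/2}\,a(t_k/2),\qquad D_k=A(t_k/2)-A_{k+L}.$$
The intervals $[t_k/2,t_{k+L}]$ have bounded overlap, so $\sum_kD_k\le C\mu$. For $t\in[t_k,t_{k+2}]$, write $\alpha(t)=\vec H_{t-t_k/2}\,\alpha(t_k/2)$ and $\partial_tu=e^{Kt}\Div\alpha$. Then \eqref{dom}, \eqref{divH} and the monotonicity in \eqref{LY} give $|\nabla u|+\sqrt t\,|\partial_tu|\le Cb_k$. Consequently
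\begin{equation}\label{heat_pt}
|\nabla v_k|\le Cb_k,\qquad|v_k-v_{k+1}|\le Cr_kb_k.
\end{equation}
In particular $\|\nabla v_0\|_1+\|\nabla v_N\|_1\le C\mu$. It remains to bound $\mathcal J$ and $\mathcal I$.

\subsection{The cost of the corrections}
Put $\kappa_l=q^{-l/2}$ and $\psi_{j,i}=H_{t_j-t_i}\one_{W_j}$ for $i\le j$. Given $k<j$, let $i=k+L$ and $l=j-i$. If $l\le1$, then $\lambda_{j-k+1}\ge1$ and $\Omega_{j,k}$ is empty. If $l\ge2$, then $\lambda_{j-k+1}\ge(C_*+1)\kappa_l$, while $|\phi_j-\psi_{j,i}|\le C_*\kappa_l$ by \eqref{S3}. Hence $\Omega_{j,k}\subset\{\psi_{j,i}>\kappa_l\}$. From \eqref{heat_pt} and \eqref{defect} we deduce
\begin{equation}\label{Jheat}
\mathcal J\le C\mu+C\sum_{j=2}^N\sum_{l=2}^j\kappa_l\int_{\{\psi_{j,j-l}>\kappa_l\}}a_{j-l}.
\end{equation}

Fix $j$ and abbreviate $\psi_i=\psi_{j,i}$. By \eqref{defect},
\begin{equation}\label{apsi}
\int a_i\psi_i\le\beta_j+A_i-A_j.
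\end{equation}
Consider the functions $\Phi_l(s)=\kappa_ls/(\kappa_l+s)$, $s\ge0$. They satisfy $0\le\Phi_l\le\min(s,\kappa_l)$, $|\Phi_l''|\le2/\kappa_l$ and
$$\Phi_{l-1}(s)-\Phi_l(s)=\frac{(\kappa_{l-1}-\kappa_l)s^2}{(\kappa_{l-1}+s)(\kappa_l+s)}\ge c\,\kappa_l\one_{\{s>\kappa_l\}}.$$
Let $l\ge2$, $i=j-l$, $\sigma=t_{i+1}-t_i$ and $g_s=H_{\sigma-s}\psi_{i+1}$ for $0\le s\le\sigma$. Since $t_j-t_{i+1}\ge ct_j$, inequality \eqref{revP} gives $|\nabla g_s|^2\le Cg_s/t_j$. By Duhamel's formula,
\begin{align*}
\Phi_{l-1}(\psi_i)-H_\sigma\Phi_{l-1}(\psi_{i+1})&=-\int_0^\sigma H_s\big(\Phi_{l-1}''(g_s)|\nabla g_s|^2\big)\dd s\\
&\le\frac{C\sigma}{\kappa_lt_j}\,\psi_i\le C\kappa_l\psi_i.
\end{align*}
Put $J_l=\int a_{j-l}\Phi_l(\psi_{j-l})\ge0$. Integrate the last inequality against $a_i$, and use \eqref{defect} and \eqref{apsi}:
$$\int a_i\Phi_{l-1}(\psi_i)\le J_{l-1}+\kappa_{l-1}(A_i-A_{i+1})+C\kappa_l(\beta_j+A_i-A_j).$$
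Subtracting $J_l$, we find
$$c\,\kappa_l\int_{\{\psi_{j-l}>\kappa_l\}}a_{j-l}\le J_{l-1}-J_l+C\kappa_l(\beta_j+A_{j-l}-A_j).$$
The sum over $l$ telescopes, and $J_1\le\beta_j+A_{j-1}-A_j$ by \eqref{apsi}. Since $\sum_j(A_{j-l}-A_j)\le l\mu$, Lemma \ref{lem_cal}(i) and \eqref{Jheat} give $\mathcal J\le C\mu$.

\subsection{Alignment throughout a time interval}
Lemma \ref{lem_cal} controls the direction of $\nabla u$ only at the times $t_k$. In the Gaussian tails this direction can change very quickly, so we need the differential equation once more. We shall prove that
\begin{equation}\label{block}
\int_{E_k}|\nabla v_k|\le C(D_k+\beta_{k+1})\qquad(0<k<N).
\end{equation}
This gives $\mathcal I\le C\mu$ and completes the proof of Proposition \ref{prop} for the heat flow.

\subsubsection*{Step 1: Dissipation}
Let $\tau=t_k/2$. We may assume that $a(\tau)\not\equiv0$. For $t>\tau$ put
$$w(t)=H_{t-\tau}a(\tau)>0,\qquad\xi=\alpha/w,\qquad\text{so that }|\xi|\le1.$$
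The equations for $\alpha$ and $w$ show that $e=w-|\alpha|^2/w\ge0$ satisfies
$$(\partial_t-\Delta)e=2w|\nabla\xi|^2+2w\big(\Ric(\xi,\xi)+K|\xi|^2\big)\ge2w|\nabla\xi|^2.$$
The maximum principle on an exhaustion of $\M$ gives
$$e(t_{k+2})\ge2\int_{t_k}^{t_{k+2}}H_{t_{k+2}-t}\big(w|\nabla\xi|^2\big)\dd t.$$
Integrating over $\M$ and using $e\le2(w-a)$, we get
\begin{equation}\label{diss}
\int_{t_k}^{t_{k+2}}\!\!\int w|\nabla\xi|^2\dd t\le D_k.
\end{equation}

\subsubsection*{Step 2: A field that does not depend on time}
By \eqref{diss} there is $t'\in I_{k+1}$ such that $Z=\xi(t')$ satisfies $\int w(t')|\nabla Z|^2\le CD_k/t_k$. For $t\in I_k$, \eqref{LY} gives $w(t)\le Cw(t_{k+1})$ and $w(t)\le Cw(t')$. Therefore
\begin{equation}\label{dissZ}
\int_{I_k}\int w|\nabla Z|^2\dd t\le CD_k.
\end{equation}
For $t\in[t_k,t_{k+2}]$ let $\Theta(t)=\vec H_{2t_k-t}\theta(2t_k)$. Then $|\Theta|\le1$ and
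$$\int w(t)\big(1-\xi(t)\cdot\Theta(t)\big)=A(\tau)-A(2t_k)\le D_k.$$
By Chebyshev's inequality, $|\xi(t)-\Theta(t)|\le\ep$ and $|\xi(t)|\ge1-\ep$ outside a set of $w(t)$-measure at most $CD_k$. Moreover $|\Theta(t)-\Theta(t')|\le\ep$, by \eqref{S3} and the choice of $q$. We use this at the times $t$ and $t'$. For each $t\in I_k$ we obtain a set $\mathcal E_t$ such that
\begin{equation}\label{Et}
\int_{\mathcal E_t}w(t)\le CD_k,\qquad|\xi(t)-Z|\le3\ep\ \text{ and }\ |\xi(t)|\ge1-\ep\ \text{ outside }\mathcal E_t.
\end{equation}
In particular $\xi(t)\cdot Z\ge\frac78$ outside $\mathcal E_t$.

Let $\mathcal E=\mathcal E_{t_{k+1}}\cup W_{k+1}$. Since $|\nabla v_k|\le Cw(t_{k+1})$, \eqref{Et} and \eqref{defect} give $\int_{\mathcal E}|\nabla v_k|\le C(D_k+\beta_{k+1})$. Outside $\mathcal E$ we have
$$|Z-Y_k|\le|Z-\xi(t_{k+1})|+|\xi(t_{k+1})-\theta_{k+1}|+|\theta_{k+1}-Y_{k+1}|+|Y_{k+1}-Y_k|\le7\ep<\tfrac1{12}.$$
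So \eqref{block} will follow from
\begin{equation}\label{block2}
\int_{\{\nabla v_k\cdot Z\le\frac13|\nabla v_k|\}}|\nabla v_k|\le CD_k.
\end{equation}

\subsubsection*{Step 3: A convex energy}
Fix a smooth convex function $\chi:\R\to[0,\infty)$ which is affine on $(-\infty,0]$, positive on $(-\infty,\frac12)$ and zero on $[\frac12,\infty)$. Then $\chi'\le0$ and $\chi(s)-s\chi'(s)\ge0$. Hence $\ell\chi(s/\ell)$ is convex in $(\ell,s)$ and nondecreasing in $\ell>0$. For $t\in I_k$ and $p\in T_x\M$ define
\begin{gather*}
\vartheta(t)=\Big(\frac{t-\tau}{t_{k+1}-\tau}\Big)^{C_0}\in[2^{-C_0},1],\qquad\omega=\vartheta(t)e^{Kt}w(x,t),\\
\Lambda_t(x,p)=\ell\,\chi\Big(\frac{p\cdot Z(x)}{\ell}\Big),\qquad\ell=\sqrt{|p|^2+\omega^2}.
\end{gather*}
The function $\Lambda_t$ is convex in $p$, and it is nondecreasing in $t$ by \eqref{LY}. Also $\Lambda_t(p)\ge\chi(\frac13)|p|$ whenever $p\cdot Z\le\frac13|p|$.

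At $p=\nabla u(t)$ we have $p/\ell=\xi/\sqrt{|\xi|^2+\vartheta^2}$. If $\xi\cdot Z>\frac34$, then $p\cdot Z/\ell>\frac3{4\sqrt2}>\frac12$. Thus $\Lambda_t(\nabla u)$ and the field
$$\mathcal A(t)=(\nabla_p\Lambda_t)(\nabla u(t))=\big(\chi(s)-s\chi'(s)\big)\frac p\ell+\chi'(s)Z,\qquad s=\frac{p\cdot Z}{\ell},$$
both vanish on $\{\xi\cdot Z>\frac34\}$. Put $\varphi=\min\{1,(7-8\,\xi\cdot Z)_+\}$, which equals one on the complement of this set. Then $|\mathcal A|\le C$ and
\begin{equation}\label{divA}
|\Div\mathcal A|\le C\varphi\big(|\nabla\xi|+|\nabla Z|\big),\qquad|\nabla\varphi|\le C\big(|\nabla\xi|+|\nabla Z|\big),\qquad\varphi\le\one_{\mathcal E_t}.
\end{equation}

Take a partition $t_k=s_0<\dots<s_n=t_{k+1}$ and let $U_i=\max_{i'\ge i}u(s_{i'})$. Where $U_i>U_{i+1}$ we have $\nabla U_i=\nabla u(s_i)$ almost everywhere, and elsewhere $\nabla U_i=\nabla U_{i+1}$ almost everywhere. Convexity in $p$ and monotonicity in $t$ yield
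$$\Lambda_{s_i}(\nabla U_i)\le\Lambda_{s_{i+1}}(\nabla U_{i+1})+\mathcal A(s_i)\cdot\nabla(U_i-U_{i+1}).$$
Multiply by $\zeta_R$, sum over $i$ and integrate by parts, using $0\le U_i-U_{i+1}\le|u(s_i)-u(s_{i+1})|$. As the mesh tends to zero, $U_0\to v_k$ locally uniformly, with locally bounded gradients. We use the weak lower semicontinuity of convex integrals and then let $R\to\infty$. The result is
\begin{equation}\label{energy}
\int\Lambda_{t_k}(\nabla v_k)\le\int\Lambda_{t_{k+1}}(\nabla u(t_{k+1}))+\int_{I_k}\int|\partial_tu|\,|\Div\mathcal A|\dd t.
\end{equation}

\subsubsection*{Step 4: Conclusion}
The first term on the right of \eqref{energy} is at most $CD_k$, by \eqref{Et}. For the second, $\partial_tu=e^{Kt}(w\Div\xi+\xi\cdot\nabla w)$, so \eqref{divA} gives
$$|\partial_tu|\,|\Div\mathcal A|\le Cw\big(|\nabla\xi|^2+|\nabla Z|^2\big)+C\varphi^2\frac{|\nabla w|^2}w.$$
Multiply \eqref{LY} by $(\zeta_R\varphi)^2$, integrate by parts, absorb the cross term by Cauchy--Schwarz and let $R\to\infty$. This gives
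$$\int\varphi^2\frac{|\nabla w|^2}w\le C\int w|\nabla\varphi|^2+\frac C{t_k}\int\varphi^2w.$$
By \eqref{diss}, \eqref{dissZ}, \eqref{Et} and \eqref{divA}, the right side of \eqref{energy} is at most $CD_k$. This proves \eqref{block2}. \qed

\section{Proof of Proposition \ref{prop} - Poisson kernel}

\subsection{Preliminaries}
Here alignment is easier, because the kernel has polynomial tails. The new difficulty is that $\partial_tu$ is a Riesz transform of $\nabla u$ and is not dominated by a Poisson average of $|\nabla u|$. We therefore make corrections only where $\partial_tu$ is small.

Define
$$b_k=P_{t_k/2}\,a(t_k/2)\ge a_k,\qquad D_k=\int(b_k-a_k)=A(t_k/2)-A_k.$$
Since $\partial_t^2u=-\Div\nabla u$, \eqref{pois3} provides a constant $C_1$, independent of $q\le\frac65$, such that
\begin{equation}\label{pois_pt}
|\nabla u|+t_k|\partial_t\nabla u|+t_k|\partial_t^2u|\le C_1b_k\qquad\text{for }t\in[t_k,t_{k+2}].
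\end{equation}
Choose $q\in(1,\frac65]$ with $C_1(q-1)\le\ep$. Then $\sum_kD_k\le C\mu$ and $\|\nabla v_k\|_1\le C\mu$. We apply Lemma \ref{lem_cal} with
$$G_k=\{|\partial_tu(t_k)|\le b_k\},\qquad\gamma=\frac1{d+4},\qquad\lambda_0=2.$$

\subsection{Alignment}
Let $x\in E_k$. The maximum of $u(x,\cdot)$ on $[t_{k-1},t_{k+2}]$ is attained in $I_k$, so $\partial_tu(x,\cdot)$ has a zero there. By \eqref{pois_pt}, $x\in G_k$ and $|\nabla v_k-\alpha_k|\le\ep b_k$ at $x$. Suppose that also $x\notin W_k$ and $b_k\le2a_k$. Then Lemma \ref{lem_cal}(ii) gives
$$\nabla v_k\cdot Y_k\ge(1-6\ep)a_k,\qquad|\nabla v_k|\le(1+2\ep)a_k,$$
which contradicts $x\in E_k$. Hence, up to a null set, $E_k\subset W_k\cup\{b_k>2a_k\}$. It follows that $\int_{E_k}|\nabla v_k|\le C(\beta_k+D_k)$, and so $\mathcal I\le C\mu$.

\subsection{The cost of the corrections}
Fix $k<j$. Put $l=j-k$, $\lambda=\lambda_{l+1}$ and $\Omega=\Omega_{j,k}$. We may assume that $\lambda<1$. By \eqref{pois_pt},
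$$|v_k-v_{k+1}|\le Ct_k\Big(|\partial_tu(t_j)|+\sum_{i=k}^jb_i\Big).$$
So the term of $\mathcal J$ with indices $j,k$ is at most
\begin{equation}\label{Jterm}
C\lambda\int_\Omega b_k+Cq^{-l}\sum_{i=k}^j\int_\Omega b_i+Cq^{-l}\int_\Omega|\partial_tu(t_j)|.
\end{equation}

By \eqref{pois2}, the set $\Omega'=\{\phi_j>c\lambda\}$ contains $B_{t_j}(x)$ for every $x\in\Omega$. Hence $\one_\Omega\le CP_{2t_j-t_i}\one_{\Omega'}$ for $k\le i\le j$. Furthermore
$$P_{2t_j-t_i}b_i=P_{2t_j-t_i/2}\,a(t_i/2)\le CP_{t_j-t_i/2}\,a(t_i/2).$$
With \eqref{defect} we obtain
\begin{equation}\label{bi}
\int_\Omega b_i\le C\int_{\{\phi_j>c\lambda\}}a_j+C\big(A(t_k/2)-A_j\big).
\end{equation}
We have $\sum_l\lambda_{l+1}\one_{\{\phi_j>c\lambda_{l+1}\}}\le C\phi_j$ and $(l+1)q^{-l}\le C\lambda_{l+1}$. Also
$$\int a_j\phi_j\le\int_{W_j}P_{t_j}b_j\le C\int_{W_j}b_j\le C(\beta_j+D_j).$$
For fixed $l$, $\sum_j\big(A(t_{j-l}/2)-A_j\big)\le Cl\mu$. By \eqref{bi}, the first two terms of \eqref{Jterm} therefore sum over $j$ and $k$ to at most $C\mu$.

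For the third term, let $x\in\Omega$ and take $R=C/\lambda$ with $C$ large. By \eqref{pois2},
$$\int_{W_j\cap B_{Rt_j}(x)}p_{t_j}(x,z)\dd z\ge\frac\lambda2.$$
Every $z$ in this domain lies in $G_j$. Integrating \eqref{pois_pt} along a minimizing geodesic from $z$ to $x$ and using \eqref{pois2}, we get $|\partial_tu(x,t_j)|\le CR^{d+2}b_j(z)$. Averaging in $z$ gives
$$|\partial_tu(t_j)|\le C\lambda^{-d-3}P_{t_j}(b_j\one_{W_j})\qquad\text{on }\Omega.$$
The third term of \eqref{Jterm} is thus at most $Cq^{-l}\lambda^{-d-3}(\beta_j+D_j)\le Cq^{-\gamma l}(\beta_j+D_j)$. This also sums to at most $C\mu$. Hence $\mathcal J\le C\mu$, and Proposition \ref{prop} is proved. \qed

\section{Proof of Theorems \ref{thm_heat} and \ref{thm_Poisson}}\label{sec_limit}

Let $g=|u_0|$, so that $V(g)\le V(u_0)$, and let $v=\sup_{0<t<T}S_tg$ be either maximal function. For $h\ge0$, \eqref{LY} or \eqref{pois} gives $S_th\le Ct^{-1}\int_0^{2t}S_sh\dd s$. By the maximal ergodic theorem \cite[Section VIII.7]{DS}, the operator $h\mapsto\sup_{0<t<T}S_th$ is of weak type $(1,1)$. In particular $v$ is finite almost everywhere.

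\subsection{Proof of part (i)}
There are $f_i\in C_c^\infty(\M)$ with $f_i\to g$ in $L^1$ and $\|\nabla f_i\|_1\to V(g)$, see \cite{MPPP}. On a fixed interval $[t_0,t_{N+1}]$, the function $\max_t|S_t(f_i-g)|$ is bounded by a multiple of $S_{t_{N+1}}|f_i-g|$, so it tends to zero in $L^1$. Proposition \ref{prop} and the lower semicontinuity of $V$ give
$$V\Big(\max_{t_0\le t\le t_{N+1}}S_tg\Big)\le C\,V(g).$$
Along a sequence of such intervals exhausting $(0,T)$, these maxima increase to $v$. Since $v$ is finite almost everywhere, the Poincar\'e inequality on small balls shows that they are bounded in $L^1_{\rm loc}$. They therefore converge to $v$ in $L^1_{\rm loc}$, and $V(v)\le C\,V(g)$.

\subsection{Proof of part (ii)}
Let $g\in W^{1,1}(\M)$. By part (i), it suffices to show that $Dv$ has no singular part. For $0<s<T$ the function $v^s=\sup_{s\le t<T}S_tg$ is locally Lipschitz, by the kernel estimates.

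Outside an $\mathcal H^{d-1}$-null set, every point $x$ is a Lebesgue point of $g$. Call the Lebesgue value $\tilde g(x)$, and put $h=|g-\tilde g(x)|$. Then $S_th(x)\to0$ as $t\to0$. Consequently
\begin{equation}\label{alt}
v(x)=\tilde g(x)\qquad\text{or}\qquad v(x)=v^s(x)\ \text{ for some rational }s.
\end{equation}

We claim that $v$ has approximate limit $v(x)$ at $x$. The lower bound holds because $v$ is lower semicontinuous. For the upper bound, let $z\in B_r(x)$ and $z'\notin B_{2r}(x)$, so that $\rho(x,z')\le2\rho(z,z')$. By \eqref{gauss} or \eqref{pois}, the kernel of $S_t$ at $(z,z')$ is at most $C$ times that of $S_{8t}$ at $(x,z')$. Hence
$$v(z)\le\max\Big\{v^s(z),\ \tilde g(x)+\sup_{t\le s}S_t(h\one_{B_{2r}(x)})(z)+C\sup_{t\le8s}S_th(x)\Big\}.$$
By the weak type inequality, the first supremum exceeds a given $\delta>0$ only on a set of measure $o(|B_r(x)|)$ as $r\to0$. Letting $r\to0$, and then $\delta\to0$ and $s\to0$, proves the claim.

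It follows that $Dv$ has no jump part. The Cantor part of the derivative of a function in $BV_{\rm loc}$ vanishes on $\mathcal H^{d-1}$-null sets and on the set where the approximate limit of the function is zero \cite[Proposition 3.92]{AFP}. We apply this in charts to $v-g$ and to the countably many functions $v-v^s$. Neither $g$ nor $v^s$ has a Cantor part, so \eqref{alt} shows that $v$ has none. Thus $v\in W^{1,1}_{\rm loc}(\M)$ and $\|\nabla v\|_1=V(v)\le C\|\nabla u_0\|_1$. \qed

\subsection{Proof of Corollary \ref{cor}}
The Ricci curvature is bounded below, so Theorem \ref{thm_heat} applies to $\sup_{t<1}H_tg$. Let $\bar g$ be the mean of $g$. For $t\ge1$ we have $\nabla H_tg=\nabla H_1H_{t-1}(g-\bar g)$, and the Poincar\'e inequality gives
$$\|\nabla H_tg\|_\infty\le C_\M\|g-\bar g\|_1\le C'_\M V(g).$$
Hence $\sup_{t\ge1}H_tg$ is Lipschitz with constant at most $C'_\M V(g)$. The function $u^*$ is the maximum of these two suprema. The variation of a maximum is at most the sum of the variations, and a maximum of two Sobolev functions is a Sobolev function. \qed

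\end{document}
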